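\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\hk}{\mathsf p}
\newcommand{\e}{\varepsilon}
\newcommand{\mb}{\mathbf 1}
\newcommand{\lal}{\langle}
\newcommand{\ral}{\rangle}

\title[Propagation of chaos in the aggregation dominated case]{Propagation of chaos without cut-off for fractional Keller--Segel equations in the aggregation dominated case}
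\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We consider $N$ particles in $\R^d$, $d\geq2$, driven by independent $a$-stable L\'evy processes, $0<a<2$, and attracting each other through an unregularized force of size $|x|^{1-\alpha}$. For $\alpha>a$ the attraction is stronger than the noise at short distances. We construct the dynamics through collisions and prove that, for every $\alpha\in(1,d+a)$ and every sensitivity, the empirical measure converges to the solution of the fractional Keller--Segel equation up to its blow-up time. This range contains the Newtonian force in every dimension, as well as attractive forces that are more singular. The convergence holds with a polynomial rate, in the uniform norm, at scales just above the interparticle distance. When the force is locally integrable we also prove convergence of the trajectories. The proof rests on test functions, adapted from $N$-body scattering theory, which see a tight cluster only through its centre of mass.
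\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When cells move by L\'evy flights and follow the gradient of a chemical that they emit, their density is modelled by the fractional Keller--Segel system
\begin{equation}\label{eq:KS}
\partial_t\rho+\chi\nabla\cdot(\rho\nabla c)+(-\Delta)^{a/2}\rho=0,\qquad -\Delta c=\rho,
\end{equation}
with $a\in(0,2)$ and a sensitivity $\chi>0$; see \cite{Esc,BC}. In dimension $d\geq2$, solutions exist for short times, and concentrated data blow up \cite{BK,HL}. We study the more general equation
\begin{equation}\label{eq:PDE}
\partial_t\rho+\nabla\cdot\big(\rho\,(K*\rho)\big)=L\rho\quad\text{on }\R^d,\qquad L=-(-\Delta)^{a/2},
\end{equation}
where $K\in C^1(\R^d\setminus\{0\};\R^d)$ satisfies, for some $\alpha>1$ and $\Lambda>0$,
\begin{equation}\label{eq:H}
K(-y)=-K(y),\qquad |K(y)|+|y|\,|\nabla K(y)|\leq\Lambda|y|^{1-\alpha}\qquad(y\neq0).
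\end{equation}
The main example is $K(y)=-\chi y/|y|^{\alpha}$, for which well-posedness and blow-up are studied in \cite{LS}. The choice $\alpha=d$ gives \eqref{eq:KS}, up to the normalization of $\chi$. The microscopic model behind \eqref{eq:PDE} is
\begin{equation}\label{eq:part}
X^i_t=X^i_0+\frac1N\sum_{j\neq i}\int_0^tK(X^i_s-X^j_s)\,ds+Z^i_t,\qquad i=1,\dots,N,
\end{equation}
where the $Z^i$ are independent isotropic $a$-stable processes.

Salem \cite{Sal} studied the limit $N\to\infty$ in the plane for $1<\alpha\leq a$, and singled out the case $\alpha>a$ as the one where no result without cut-off was available in the presence of noise. Since $a<2\leq d$, the system \eqref{eq:KS} itself always belongs to this case. We derive \eqref{eq:PDE} from \eqref{eq:part} for all $\alpha<d+a$, with no cut-off and no smallness condition, on the whole lifespan of the bounded solution. Beyond $\alpha=d+a$, the attractive equation is linearly ill-posed (Appendix \ref{app}).

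Throughout the paper $d\geq2$ and $a\in(0,2)$. We write $\lal\mu,\varphi\ral=\int\varphi\,d\mu$ and $\|f\|_{[p]}=\|f\|_{L^p}+\|f\|_{L^\infty}$, and $B(y,r)$ is the closed ball. For a configuration $x=(x_1,\dots,x_N)\in\R^{dN}$ we set $\mu_x=\frac1N\sum_i\delta_{x_i}$, and $x^{i,z}$ is obtained by replacing $x_i$ with $x_i+z$. The operators $\nabla_i$ and $L_i$ act on $x_i$. We fix a smooth radial function $\zeta$ with values in $[0,1]$, equal to $0$ on $B(0,1)$ and to $1$ outside $B(0,2)$. We also fix a smooth even probability density $\psi$ supported in $B(0,1)$ with $\psi(0)>0$, and set
\[
K^r(y)=\zeta(y/r)K(y),\qquad \psi_\ell(y)=\ell^{-d}\psi(y/\ell).
\]
Unless stated otherwise, constants $C,c>0$ do not depend on $N$, on the scales $\delta,\lambda,\e,\ell,r$ or the integer $n$ introduced below, or on the chosen solution of \eqref{eq:part}.

\section{Preliminaries and main results}

\subsection{Stable processes and the particle system}
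Let $\nu(dz)=c_{d,a}|z|^{-d-a}dz$ be the L\'evy measure of $L$, so that
\[
L\varphi(y)=\int\big(\varphi(y+z)-\varphi(y)-\mb_{|z|\leq r}\,z\cdot\nabla\varphi(y)\big)\,\nu(dz)\qquad\text{for every }r>0.
\]
The heat kernel $\hk_t$ of $L$ satisfies, for all $k\geq0$,
\begin{equation}\label{eq:heat}
\hk_t(y)\geq c\,t\,(t^{1/a}+|y|)^{-d-a},\qquad |\nabla^k\hk_t(y)|\leq C_k\,t\,(t^{1/a}+|y|)^{-d-a-k}.
\end{equation}
For $k=0$ see \cite{BG}. The case $k\geq1$ follows by iterating the identity $\nabla\hk^{(d)}_t(y)=-2\pi y\,\hk_t^{(d+2)}(|y|)$ between the kernels in dimensions $d$ and $d+2$, as in \cite{BJ}.

We work on a filtered probability space satisfying the usual conditions. It carries a L\'evy process $Z=(Z^1,\dots,Z^N)$, relative to the filtration, whose components are independent and have generator $L$. The compensated jump measure of $Z^i$ is denoted by $\bar{\mathcal N}_i$.

Two particles at distance $r$ are brought together by the attraction in a time of order $Nr^\alpha$, and separated by the noise in a time of order $r^a$. For $\alpha>a$ one must therefore allow for collisions, and the integral in \eqref{eq:part} need not converge absolutely. However, the forces inside a group of particles cancel when the equations of the group are added. We ask only for the resulting identities.

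\begin{definition}\label{def:sol}
A \emph{solution of \eqref{eq:part}} is an adapted process $X=(X^1,\dots,X^N)$ such that $X-Z$ is continuous and the following holds almost surely. For all $I\subset\{1,\dots,N\}$ and $s<t$ such that $\inf\{|X^i_u-X^j_u|:\ i\in I,\ j\notin I,\ s\leq u\leq t\}>0$,
\begin{equation}\label{eq:defsol}
\sum_{i\in I}(X^i_t-X^i_s)=\frac1N\sum_{i\in I,\ j\notin I}\int_s^tK(X^i_u-X^j_u)\,du+\sum_{i\in I}(Z^i_t-Z^i_s).
\end{equation}
We write $\mu_t=\mu_{X_t}$ for its empirical measure.
\end{definition}

Taking $I=\{i\}$ shows that a particle obeys \eqref{eq:part} exactly as long as it stays away from the others. Conversely, every solution in the usual sense is a solution in the sense of Definition \ref{def:sol}.

\subsection{The limit equation}
For an odd kernel $K$ let
\[
\BB_K(m,m';\varphi)=\frac12\iint\big(\nabla\varphi(y)-\nabla\varphi(z)\big)\cdot K(y-z)\,m(dy)\,m'(dz).
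\]
This form is symmetric in $(m,m')$, and $\BB_K(m,m;\varphi)=\lal m,(K*m)\cdot\nabla\varphi\ral$ when $K$ is bounded. Under \eqref{eq:H} with $\alpha<d+2$, it converges absolutely for $m,m'\in L^1\cap L^\infty$ and $\varphi\in C^2_b$. A \emph{bounded solution} of \eqref{eq:PDE} on $[0,T]$ is a weakly continuous family of probability densities with $\sup_t\|\rho_t\|_{L^\infty}<\infty$ and
\begin{equation}\label{eq:weak}
\lal\rho_t,\varphi\ral=\lal\rho_0,\varphi\ral+\int_0^t\big(\lal\rho_s,L\varphi\ral+\BB_K(\rho_s,\rho_s;\varphi)\big)\,ds\qquad\text{for all }\varphi\in C^2_b(\R^d).
\end{equation}

\begin{proposition}\label{prop:PDE}
Assume \eqref{eq:H} with $1<\alpha<d+a$, and let $\rho_0\in W^{1,1}\cap W^{1,\infty}$ be a probability density. There are $T^*\in(0,\infty]$ and $(\rho_t)_{t<T^*}$ such that, for every $T<T^*$, $\rho$ is the unique bounded solution on $[0,T]$ starting from $\rho_0$, and $\sup_{t\leq T}\|\nabla\rho_t\|_{[1]}<\infty$. If $T^*<\infty$, then $\|\rho_t\|_{L^\infty}\to\infty$ as $t\to T^*$.
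\end{proposition}

\subsection{Main results}
We first review earlier work on attractive kernels, using the three regimes of \cite{Sal}.

In the \emph{diffusion dominated} case $\alpha<a$, propagation of chaos in the plane is due to Godinho and Qui\~ninao \cite{GQ} for Brownian noise and to Salem \cite{Sal} for $1<\alpha<a<2$. Both use the entropy dissipation to control the force, and both allow rougher initial data than we do.

In the \emph{fair competition} case $\alpha=a$, Salem \cite{Sal} obtained convergence along subsequences for $a$ close to $2$ and $\chi$ small. For the classical model $\alpha=a=d=2$ we refer to Fournier and Jourdain \cite{FJ}, Bresch, Jabin and Wang \cite{BJW} and Tardy \cite{Tar}.

In the \emph{aggregation dominated} case $\alpha>a$, the results we know with stable noise regularize the force. Huang and Liu \cite{HL} use a cut-off, and Olivera and Simon \cite{OS} use a moderate interaction. Without noise, Carrillo, Choi and Hauray \cite{CCH} treat $\alpha<d$ by preventing collisions. The closest result is the recent one of Nguyen and Serfaty \cite{NS}, also without noise. They reach the lifespan of the smooth solution for $\alpha<d$, and for $\alpha=d=2$ with a weak continuation after collisions. For $\alpha=d\geq3$ they obtain convergence for a short time from well separated initial positions. For $\alpha>d$ their time interval shrinks to zero as $N\to\infty$. In these last two cases they show that collisions can occur on the same time scales. The modulated energy method \cite{Ser} does reach $\alpha\geq d$, but it relies on the sign of the interaction and does not apply to these attractive forces.

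Our first result says that the particle system can always be continued.

\begin{theorem}\label{thm:exist}
Assume \eqref{eq:H} for some $\alpha>1$. For every $N$ and every initial law on $\R^{dN}$, there is a solution of \eqref{eq:part} on $[0,\infty)$. More precisely, the laws of the systems with kernel $K^\e$ are tight as $\e\to0$, and every limit point is the law of a solution.
\end{theorem}

We do not claim uniqueness. The main result holds for every solution, with uniform constants.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and $a\in(0,2)$, and assume \eqref{eq:H} with
\[
1<\alpha<d+a.
\]
Let $\rho$ and $T^*$ be as in Proposition \ref{prop:PDE}, and let $T<T^*$. For each $N$, let $X$ be any solution of \eqref{eq:part} whose initial law is $\rho_0^{\otimes N}$.
\begin{itemize}
\item[$(i)$] For every small enough $\eta>0$ there is $\theta>0$ such that, with $\ell=N^{-(1-\eta)/d}$ and for all $A>0$,
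\begin{equation}\label{eq:main}
\Pb\Big(\sup_{t\leq T}\|\mu_t*\psi_\ell-\rho_t\|_{L^\infty(\R^d)}>N^{-\theta}\Big)\leq C_AN^{-A}.
\end{equation}
In particular $\sup_{t\leq T}d_{BL}(\mu_t,\rho_t)\to0$ in probability, where $d_{BL}$ is the bounded Lipschitz distance.
\item[$(ii)$] Assume in addition that $\alpha<d+1$, and let $\bar X^i_t=X^i_0+\int_0^t(K*\rho_s)(\bar X^i_s)\,ds+Z^i_t$. There is $\theta'>0$ such that
\[
\frac1N\sum_{i=1}^N\E\Big[1\wedge\sup_{t\leq T}|X^i_t-\bar X^i_t|\Big]\leq CN^{-\theta'}.
\]
\end{itemize}
\end{theorem}

For exchangeable solutions, such as those given by Theorem \ref{thm:exist}, point $(i)$ implies that the law of $X_t$ is $\rho_t$-chaotic \cite[Proposition 2.2]{Szn}. In $(ii)$ we have $K\in L^1+L^\infty$, so $K*\rho_s$ is bounded and Lipschitz and the $\bar X^i$ are well defined and independent. Point $(ii)$ therefore gives propagation of chaos on path space. Both points apply to the Newtonian system \eqref{eq:KS} for every $d\geq2$, $a\in(0,2)$ and $\chi>0$. To our knowledge this is the first derivation of \eqref{eq:KS} from its particle system without cut-off, and the first mean field limit on a fixed time interval for attractive forces more singular than the Newtonian one.

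Here is the idea of the proof. We never estimate the force between particles closer than a distance $\delta\ll N^{-1/d}$. Instead we modify each test function so that it depends on such particles only through their centre of mass. Their mutual force then drops out of It\^o's formula (Section \ref{sec:cluster}). If balls of radius $\ell$ contain at most $n\approx N\ell^d$ particles, the resulting errors at scale $\ell$ are essentially
\[
n^5(\delta/\ell)^{2-a}\quad\text{from the noise},\qquad\qquad \ell^{\,a-(\alpha-d)_+}(\ell/\delta)^{d+1}\quad\text{from the remaining forces}.
\]
Both can be made small when $a<2$ and $\alpha<d+a$. The mollified empirical measure is then an approximate solution of \eqref{eq:PDE}. A stability estimate in $L^p\cap L^\infty$ (Section \ref{sec:PDE}) keeps it close to $\rho$, which in turn propagates the bound on $n$ (Section \ref{sec:conv}). Point $(ii)$ also requires that a given particle rarely belongs to a cluster (Section \ref{sec:traj}).

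Several ingredients come from elsewhere. Smooth functions that depend only on centres of mass near collisions were introduced in $N$-body scattering theory by Graf \cite{Gra}; see also Yafaev \cite{Yaf}. We need a local version, with constants that are polynomial in $n$ and independent of $N$. We obtain it from the penalized $k$-means functional of \cite{KJ} and a one-point exchange argument of the kind used in \cite{TV}. Comparing a mollified empirical measure with the limit through Duhamel's formula is standard for moderate interactions \cite{FLO,OS}, and uniform norms near the microscopic scale are central in \cite{NS}. Moving the test function with an averaged velocity is a device from \cite{CV,KN}. The two-particle computation of Section \ref{sec:traj} is modelled on \cite{FJ,Sal}.

\section{Cluster estimates}\label{sec:cluster}

\subsection{Useful estimates}
When $\alpha<d+a$ we fix exponents $\gamma$ and $p\in(1,\infty)$, with conjugate $p'$, such that
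\[
(\alpha-d)_+<\gamma<a,\qquad\gamma\neq1,\qquad \gamma<1\ \text{ if }\alpha<d+1,\qquad(\alpha-1)p'>d.
\]
On bounded sets we then have $|K(y)|+|y||\nabla K(y)|\leq C|y|^{1-d-\gamma}$. Outside the unit ball, $K$ and $\nabla K$ belong to $L^{p'}\cap L^\infty$. All radii below satisfy $0<\ell\leq1$ and $\ell\leq r\leq1+T^{1/a}$. By H\"older's inequality,
\begin{equation}\label{eq:Kf}
\|K^r*f\|_{L^\infty}+\|\nabla K^r*f\|_{L^\infty}\leq Cr^{-\gamma}\|f\|_{[p]}\leq Cr^{-\gamma}\|f\|_{[1]}.
\end{equation}
Let $\mu$ be a probability measure with $\mu(B(y,\ell))\leq C\ell^d$ for all $y$. Summing over dyadic annuli gives
\begin{equation}\label{eq:Kmu}
\|\nabla K^r*\mu\|_{L^\infty}\leq Cr^{-\gamma},\qquad \sup_y\int_{B(y,4r)}(\ell+|y-z|)^{1-d-\gamma}\mu(dz)\leq C(\ell^{1-\gamma}+r^{1-\gamma}).
\end{equation}
The second inequality also bounds $\|(K^\ell-K^r)*\mu\|_{L^\infty}$.

We set $\Gamma_r(y)=r^a(r+|y|)^{-d-a}$. Its integral does not depend on $r$, it is at most $r^{-d}$, and $\Gamma_r(y+z)\leq C\Gamma_r(y)$ for $|z|\leq10r$.

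\begin{lemma}\label{lem:use}
\begin{itemize}
\item[$(i)$] For $0<\delta\leq r$, $\ \int(|z|\wedge\delta)^2\,\Gamma_r(y+z)\,\nu(dz)\leq C\delta^{2-a}\Gamma_r(y)$.
\item[$(ii)$] Let $G_u=\hk_u*\psi_\ell$, $G_0=\psi_\ell$ and $r=\ell+u^{1/a}$. For $0\leq k\leq4$,
\[
|\nabla^kG_u(y)|\leq C(r+|y|)^{-k}\Gamma_r(y),\qquad|\nabla^2LG_u(y)|\leq Cr^{-2-a}\Gamma_r(y).
\]
\item[$(iii)$] With the same $r=r(u)$,
\[
\int_0^Tr^{-\gamma}du\leq C,\quad\int_0^Tr^{-2}du\leq C\ell^{a-2},\quad\int_0^Tr^{-d-a}du\leq C\ell^{-d},\quad\int_0^T\ell\,r^{-1-\gamma}du\leq C\ell^{\frac{a-\gamma}2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ If $|y|\leq r$ or $|y+z|\geq|y|/2$, then $\Gamma_r(y+z)\leq C\Gamma_r(y)$. Otherwise $|z|\geq|y|/2\geq r/2$, and these $z$ contribute at most $C\delta^2|y|^{-d-a}\leq C\delta^2r^{-a}\Gamma_r(y)$.

$(ii)$ For $|y|\leq2r$ use $|\nabla^kG_u|\leq\min(\|\nabla^k\hk_u\|_{L^\infty},\|\nabla^k\psi_\ell\|_{L^\infty})\leq Cr^{-d-k}$. For $|y|>2r$ use \eqref{eq:heat} and the support of $\psi_\ell$. For $L\nabla^2G_u$, use Taylor's formula when $|z|\leq r$, and $(i)$ with $\delta=r$ when $|z|>r$.

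$(iii)$ The first three bounds are direct, since $\gamma<a<2$. For the last one use $\ell/r\leq(\ell/r)^{(a-\gamma)/2}$.
\end{proof}

\subsection{Test functions adapted to clusters}
We fix an integer $n\geq2$ and lengths $\delta,\lambda,\ell$ with
\begin{equation}\label{eq:scales}
\lambda=40n^2\delta,\qquad 4n\lambda\leq\ell.
\end{equation}
Let $\OO_n\subset\R^{dN}$ be the open set of configurations having at most $n$ points, counted with multiplicity, in every closed ball of radius $\ell$. We call a $C^1$ function $F$ on $\R^{dN}$ \emph{flat} if
\[
\nabla_iF(x)=\nabla_jF(x)\qquad\text{whenever }x\in\OO_n\text{ and }|x_i-x_j|<3\delta.
\]

For a partition $\pi$ of $\{1,\dots,N\}$, let $P_\pi$ be the orthogonal projection of $\R^{dN}$ that replaces each point by the barycentre of its block. Define
\[
E_\pi(y)=|y-P_\pi y|^2+\lambda^2\,\#\pi=|y|^2-|P_\pi y|^2+\lambda^2\,\#\pi,
\]
where $\#\pi$ is the number of blocks. If $\pi\neq\pi'$, then $E_\pi-E_{\pi'}$ is a nonconstant polynomial. Hence, for almost every $y$, there is a unique partition $\pi(y)$ minimizing $E_\pi(y)$. Let $U=(U_1,\dots,U_N)$ have independent components with density $\psi$, and set
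\[
\vartheta_\pi(x)=\Pb\big(\pi(x+\delta U)=\pi\big),\qquad F^\flat(x)=\sum_\pi\vartheta_\pi(x)F(P_\pi x),\qquad\mu^\flat_x=\sum_\pi\vartheta_\pi(x)\,\mu_{P_\pi x}.
\]
The $\vartheta_\pi$ form a smooth partition of unity with bounded derivatives. They are invariant under a common translation of all the points. Differentiating the density of $U_i$ gives
\begin{equation}\label{eq:dtheta}
\sum_\pi|\nabla_i^k\vartheta_\pi|\leq C\delta^{-k},\qquad k=1,2.
\end{equation}

\begin{lemma}\label{lem:flat}
\begin{itemize}
\item[$(i)$] If $\max_l|y_l-x_l|\leq\delta$ and $\pi$ minimizes $E_\pi(y)$, then $|x_i-x_j|\leq3\lambda$ for all $i,j$ in the same block of $\pi$. In particular this holds for $x$ in the support of $\vartheta_\pi$.
\item[$(ii)$] For every $F\in C^1(\R^{dN})$, the function $F^\flat$ is flat.
\end{itemize}
\end{lemma}

\begin{proof}
Merging two blocks of sizes $k,k'$ and barycentres $c,c'$ increases $|y-P_\pi y|^2$ by $\frac{kk'}{k+k'}|c-c'|^2$. In particular, adding $y_i$ to the second block costs $\frac{k'}{k'+1}|y_i-c'|^2$. Removing $y_i$ from the first block, when $k\geq2$, saves $\frac k{k-1}|y_i-c|^2$.

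$(i)$ Turning $i$ into a singleton cannot lower $E_\pi(y)$. So every $y_i$ is within $\lambda$ of the barycentre of its block, and $x_i$ is within $\lambda+\delta$ of that point.

$(ii)$ Let $x\in\OO_n$, and let $y,\pi$ be as in $(i)$. By the previous step, all blocks have at most $n$ elements. Suppose that $i$ and $j$ lie in different blocks, with sizes $k,k'$ and barycentres $c,c'$. Merging these blocks cannot lower $E_\pi(y)$, so $|c-c'|\geq\lambda/n$. Moving $i$ to the block of $j$ cannot lower it either, so
\[
|y_i-c|^2\leq\frac{k'}{k'+1}|y_i-c'|^2,
\]
which is trivial if $k=1$. It follows that $|y_i-c'|\geq|c-c'|/2$, and then
\[
|y_i-c'|^2-|y_i-c|^2\geq\frac{|y_i-c'|^2}{k'+1}\geq\frac{|c-c'|^2}{8n}.
\]
Adding the same inequality for $j$, with $c$ and $c'$ exchanged, gives $2(y_i-y_j)\cdot(c-c')\geq|c-c'|^2/(4n)$. Therefore $|y_i-y_j|\geq\lambda/(8n^2)=5\delta$, and $|x_i-x_j|\geq3\delta$.

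On the open set $\{x\in\OO_n:|x_i-x_j|<3\delta\}$, the minimization defining $\pi(x+\delta U)$ can thus be restricted to partitions in which $i$ and $j$ share a block. For these partitions, $P_\pi y$ and the differences $E_\pi(y)-E_{\pi'}(y)$ are unchanged by $(y_i,y_j)\mapsto(y_i+v,y_j-v)$. So $F^\flat$ is locally invariant under such shifts.
\end{proof}

For $\varphi\in C^2_b(\R^d)$ we measure the effect of the modification by
\[
R_\varphi(x)=N\lal\mu^\flat_x-\mu_x,\varphi\ral,\qquad\quad S_k(x)=\sum_\pi\vartheta_\pi(x)(P_\pi x)_k-x_k.
\]
By Lemma \ref{lem:flat}, the functions $\lal\mu_x^\flat,\varphi\ral$ and $x_k+S_k(x)$ are flat, and $|S_k|\leq3\lambda$. Both $R_\varphi$ and $S_k$ belong to $C^2_b(\R^{dN})$. Translation invariance gives
\begin{equation}\label{eq:transl}
\sum_i\nabla_iR_\varphi=R_{\nabla\varphi},\qquad\sum_i\nabla_iS_k=0.
\end{equation}

\begin{lemma}\label{lem:R}
Let $x\in\OO_{n-1}$. Set $\mb_i(y)=1$ if $|y-x_j|\leq4\lambda$ for some $j\neq i$, and $\mb_i(y)=0$ otherwise. Let $A_i(y)=\mb_i(y)\sup_{B(y,\ell)}|\nabla^2\varphi|$. Then, for all $i$ and $z\in\R^d$,
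\begin{align}
|R_\varphi(x)|&\leq C\lambda^2\sum_jA_j(x_j),\label{eq:R0}\\
|\nabla_iR_\varphi(x)|&\leq Cn^5\delta\,A_i(x_i),\label{eq:R1}\\
|R_\varphi(x^{i,z})-R_\varphi(x)|&\leq Cn^5\delta\,(|z|\wedge\delta)\big(A_i(x_i)+A_i(x_i+z)\big),\label{eq:R2}\\
|L_iR_\varphi(x)|&\leq Cn^5\int(|z|\wedge\delta)^2\big(A_i(x_i)+A_i(x_i+z)\big)\,\nu(dz).\label{eq:R3}
\end{align}
The bounds \eqref{eq:R1}--\eqref{eq:R3} also hold for $S=(S_1,\dots,S_N)$, in the norm $\sum_k|S_k|$, with $A_i=\delta^{-1}\mb_i$. Moreover $\nabla_iS_k(x)=0$ if $|x_i-x_k|>\ell$.
\end{lemma}

\begin{proof}
Write $R_\varphi=\sum_\pi\vartheta_\pi e_\pi$, with $e_\pi(x)=\sum_j[\varphi((P_\pi x)_j)-\varphi(x_j)]$. Expand $\varphi$ around the barycentre of each block. Singletons contribute nothing and the first order terms cancel, which proves \eqref{eq:R0}.

$\diamond$ \emph{Locality.} The construction applies, with the same $\delta$ and $\lambda$, to any subconfiguration $x_I=(x_j)_{j\in I}$. Suppose that all distances between $x_I$ and $x_{I^c}$ exceed $3\lambda$. By Lemma \ref{lem:flat}$(i)$, no block of $\pi(x+\delta U)$ meets both $I$ and $I^c$. The minimization splits, and
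\begin{equation}\label{eq:split}
R_\varphi(x)=R_\varphi(x_I)+R_\varphi(x_{I^c}).
\end{equation}
Now let $x'=x^{i,z}$ for some $z$, so that $x'\in\OO_n$. Join two points of $x'$ when their distance is at most $3\lambda$, and let $I$ be the connected component of $i$. It has at most $n$ elements, since otherwise $n+1$ points would lie in $B(x'_i,3n\lambda)$. Hence $x'_I$ is contained in that ball. Identity \eqref{eq:split} holds near $x'$ for this $I$.

$\diamond$ \emph{Derivatives.} Let $A'=\sup_{B(x'_i,3n\lambda)}|\nabla^2\varphi|$ if $I\neq\{i\}$, and $A'=0$ otherwise. For every partition $\pi$ of $I$ such that $x'_I$ is in the support of $\vartheta_\pi$, we have at $x'_I$
\[
|e_\pi|\leq Cn\lambda^2A',\qquad|\nabla_ie_\pi|=|\nabla\varphi((P_\pi x'_I)_i)-\nabla\varphi(x'_i)|\leq C\lambda A',\qquad|\nabla_i^2e_\pi|\leq CA'.
\]
By \eqref{eq:dtheta}, $|\nabla_i^kR_\varphi(x')|\leq Cn\lambda^2\delta^{-k}A'\leq Cn^5\delta^{2-k}A'$ for $k=1,2$. If $|z|\leq\delta$, then $A'\leq A_i(x_i)$. This proves \eqref{eq:R1}, and \eqref{eq:R2} for $|z|\leq\delta$. It also gives
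\[
|R_\varphi(x^{i,z})-R_\varphi(x)-z\cdot\nabla_iR_\varphi(x)|\leq Cn^5|z|^2A_i(x_i)\qquad\text{for }|z|\leq\delta.
\]

$\diamond$ \emph{Long jumps.} Let $\hat x$ be the configuration $x$ with the $i$-th point deleted. By \eqref{eq:split}, for every $z$,
\[
|R_\varphi(x^{i,z})-R_\varphi(\hat x)|=|R_\varphi(x'_I)-R_\varphi(x'_{I\setminus\{i\}})|\leq Cn\lambda^2A_i(x_i+z).
\]
Using this for $z$ and for $0$ proves \eqref{eq:R2} for $|z|>\delta$, and \eqref{eq:R3} follows.

For $S$ the same argument applies with $e_\pi(x)=P_\pi x-x$. On $I$, its norm is at most $3n\lambda$, the norm of $\nabla_ie_\pi$ is at most $C$, and $\nabla_i^2e_\pi=0$. These are the previous bounds with $A'=\lambda^{-1}\leq\delta^{-1}$. Finally, for $k\notin I$ the function $S_k$ does not depend on $x_i$ locally, which gives the last claim.
\end{proof}

\subsection{It\^o's formula and existence of the particle system}
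Let
\[
\GG F(x)=\sum_i(K^\delta*\mu_x)(x_i)\cdot\nabla_iF(x)+\sum_iL_iF(x)
\]
be the generator of the system with cut-off $\delta$. On flat functions, every solution of the system without cut-off has this generator.

\begin{lemma}\label{lem:ito}
Let $X$ be a solution of \eqref{eq:part}. Let $\KK\subset\OO_n$ be closed, and let $\tau$ be a bounded stopping time such that $X_t\in\KK$ for $t<\tau$. If $F\in C^2(\R^{dN})$ is flat, then for $t\leq\tau$
\begin{equation}\label{eq:ito}
\begin{split}
F(X_t)=F(X_0)&+\sum_i\int_0^t(K^\delta*\mu_s)(X^i_s)\cdot\nabla_iF(X_s)\,ds+\int_0^t\nabla F(X_{s-})\cdot dZ_s\\
&+\sum_{0<s\leq t}\big(F(X_s)-F(X_{s-})-\nabla F(X_{s-})\cdot(Z_s-Z_{s-})\big).
\end{split}
\end{equation}
If $F$ also depends smoothly on a parameter, evaluated along an adapted absolutely continuous process, the formula holds with the usual additional chain rule term.
\end{lemma}

\begin{proof}
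Fix $y\in\KK$. Let $\pi$ be the partition given by $i\sim j\iff y_i=y_j$, and let $P=P_\pi$. Choose an open ball $V_y\subset\OO_n$ centred at $y$ so small that, on $V_y$, points of the same block are closer than $\delta$ and different blocks are uniformly separated. The ball is convex and $PV_y\subset V_y$. The kernel of $P$ is spanned by the shifts $(x_i,x_j)\mapsto(x_i+v,x_j-v)$ with $i\sim j$. Flatness therefore gives $F=F\circ P$ on $V_y$.

Let $\mathsf b_i(x)=\frac1N\sum_{j\not\sim i}K(x_i-x_j)$. On $V_y$, oddness and flatness give
\[
\nabla F\cdot\mathsf b=\frac1{2N}\sum_{i\not\sim j}(\nabla_iF-\nabla_jF)\cdot K(x_i-x_j)=\sum_i(K^\delta*\mu_x)(x_i)\cdot\nabla_iF.
\]
Let $\tau'\leq\tau$ be a stopping time. On the event $\{X_{\tau'}\in V_y\}$, let $\tau''$ be the next exit time from $V_y$, truncated at $\tau$. By \eqref{eq:defsol}, on $[\tau',\tau'')$ the process $PX$ coincides with a semimartingale with differential $P(\mathsf b(X_s)ds+dZ_s)$. It\^o's formula for $F(X)=F(PX)$ shows that both sides of \eqref{eq:ito} have the same increments on $[\tau',\tau'')$. They also have the same jump at $\tau''$.

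After stopping $X$ when it leaves a large ball, we may assume that $\KK$ is compact. Cover it by finitely many of the balls $V_y$ with radii halved, and iterate the previous step, choosing each time a halved ball that contains the current position. Each completed step moves $X$ by a fixed positive distance. Since $X$ is c\`adl\`ag, $\tau$ is reached after finitely many steps. The proof with a parameter is identical.
\end{proof}

For $F\in C^2_b$, the right-hand side of \eqref{eq:ito} equals $F(X_0)+\int_0^t\GG F(X_s)ds+\MM^F_t$, where
\[
\MM^F_t=\sum_i\int_0^t\!\!\int\big(F(X_{s-}^{i,z})-F(X_{s-})\big)\,\bar{\mathcal N}_i(ds,dz).
\]
Applying the lemma to the coordinates of $x_k+S_k(x)$, we get for $t\leq\tau$
\begin{equation}\label{eq:tagged}
X^k_t+S_k(X_t)=X^k_0+S_k(X_0)+Z^k_t+\int_0^t\big((K^\delta*\mu_s)(X^k_s)+\GG S_k(X_s)\big)\,ds+\MM^{S_k}_t.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
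Here $N$ is fixed and constants may depend on it. The kernel $K^\e$ is bounded and Lipschitz, so the corresponding system has a strong solution $X^\e$. Set $Y^\e=X^\e-Z$. For small $\delta$ take $n=N+1$ and $\ell=4n\lambda$, so that $\OO_{n-1}=\R^{dN}$. If $2\e\leq\delta$ then $(K^\e)^\delta=K^\delta$, and $X^\e$ satisfies \eqref{eq:tagged} for all times. The drift and the density of the bracket in \eqref{eq:tagged} are bounded by a constant $C_\delta$ independent of $\e$. Hence, for bounded stopping times $\tau\leq\tau'\leq\tau+h$,
\[
\E\sup_{\tau\leq t\leq\tau'}|Y^\e_t-Y^\e_\tau|\leq C\delta+C_\delta(h+\sqrt h).
\]
Since $\delta$ is arbitrary, Aldous' criterion \cite[Theorem 16.10]{Bil} shows that the continuous processes $Y^\e$ are tight as $\e\to0$.

Let $(Y,Z)$ be a limit in law of $(Y^\e,Z)$, and set $X=Y+Z$. Then $Y$ is continuous. The increments of $Z$ after time $t$ remain independent of the past of $(Y,Z)$, so $Z$ is a L\'evy process in the filtration of $(Y,Z)$. By Skorokhod's representation we may assume that the convergence is almost sure. Suppose that $I$ is separated from $I^c$ on $[s,t]$ for $X$, and let $s<s'<t'<t$. For small $\e$ the same holds for $X^\e$ on $[s',t']$, with a uniform margin. By oddness, $X^\e$ then satisfies \eqref{eq:defsol} on $[s',t']$ with the kernel $K$. We pass to the limit by dominated convergence, and then let $s'\to s$ and $t'\to t$ using the continuity of $Y$.
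\end{proof}

\section{Stability and well-posedness of the limit equation}\label{sec:PDE}

From now on $\alpha<d+a$. For $a\leq1$ the transport term is not a perturbation of $L$, so we write Duhamel's formula in a moving frame.

Let $(m_s)$ be a measurable family of probability densities bounded by a constant $M$. Fix $\bar t\in(0,T]$ and $\ell\in(0,1]$. For $s\leq\bar t$ define
\begin{equation}\label{eq:frame}
r_s=\ell+(\bar t-s)^{1/a},\qquad b_s=K^{r_s}*m_s,\qquad\partial_s\xi_s(y)=b_s(\xi_s(y)),\quad\xi_0(y)=y.
\end{equation}
By \eqref{eq:Kf} and Lemma \ref{lem:use}$(iii)$, $\int_0^{\bar t}\|\nabla b_s\|_{L^\infty}ds\leq C(1+M)$. So each $\xi_s$ is a diffeomorphism of $\R^d$, and the Lipschitz constants of $\xi_s$ and $\xi_s^{-1}$ are bounded independently of $\ell$ and $\bar t$. Composition with $\xi_s$ thus changes Lebesgue norms by a bounded factor. Set
\[
Q_s[f](y)=\BB_K(f,f;g)-b_s(y)\cdot\lal f,\nabla g\ral,\qquad\text{where } g=G_{\bar t-s}(\cdot-y).
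\]
The test function $\varphi_s=G_{\bar t-s}(\cdot-\xi_s(y))$ solves
\begin{equation}\label{eq:back}
\partial_s\varphi_s+L\varphi_s+b_s(\xi_s(y))\cdot\nabla\varphi_s=0.
\end{equation}
By \eqref{eq:weak}, every bounded solution $\rho$ therefore satisfies
\begin{equation}\label{eq:duh}
(G_{\bar t-t}*\rho_t)(\xi_t(y))=(G_{\bar t}*\rho_0)(y)+\int_0^tQ_s[\rho_s](\xi_s(y))\,ds,\qquad t\leq\bar t.
\end{equation}

\begin{lemma}\label{lem:stab}
Let $f\in W^{1,1}\cap W^{1,\infty}$ and $w=m_s-f$. For $e\in\{1,p\}$, with $C$ independent of $M$,
\[
\|Q_s[m_s]-Q_s[f]\|_{[e]}\leq Cr_s^{-\gamma}\big(\|m_s\|_{[1]}+\|f\|_{[1]}\big)\|w\|_{[e]}+C\|\nabla f\|_{[1]}\|K^{r_s}*w\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
We drop the index $s$. Splitting $K=(K-K^r)+K^r$ gives
\[
Q[m](y)-Q[f](y)=\BB_{K-K^r}(w,m+f;g)+\big\lal w,(b-b(y))\cdot\nabla g\big\ral-\big\lal\nabla\cdot(f\,K^r*w),g\big\ral.
\]
We use Lemma \ref{lem:use}$(ii)$. Since $\int_{|z|\leq2r}|z|^{2-d-\gamma}dz\leq Cr^{2-\gamma}$, the first term is at most $Cr^{-\gamma}\|m+f\|_{L^\infty}(\Gamma_r*|w|)(y)$. The second is at most $C\|\nabla b\|_{L^\infty}(\Gamma_r*|w|)(y)$. The third is at most
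\[
C\|K^r*w\|_{L^\infty}(\Gamma_r*|\nabla f|)(y)+C\|\nabla K^r*w\|_{L^\infty}(\Gamma_r*|f|)(y).
\]
We conclude by \eqref{eq:Kf} and Young's inequality.
\end{proof}

We will use the singular Gronwall lemma \cite[Lemma 7.1.1]{Hen}: if $u\geq0$ is bounded and $u(t)\leq A+C\int_0^t(t-s)^{-\gamma/a}u(s)ds$ on an initial subinterval of $[0,T]$, then $u\leq C'A$ there.

\begin{proof}[Proof of Proposition \ref{prop:PDE}]
$\diamond$ \emph{Step 1: a priori estimates.} Let $m$ be a bounded solution, and use it to define the frame \eqref{eq:frame}. Apply \eqref{eq:duh} to $m$ with $\bar t=t$, use Lemma \ref{lem:stab} with $f=0$, and let $\ell\to0$. Since $\xi_t$ is onto,
\begin{equation}\label{eq:apriori}
\|m_t\|_{L^\infty}\leq\|m_0\|_{L^\infty}+C\int_0^t(t-s)^{-\gamma/a}\big(1+\|m_s\|_{L^\infty}\big)^2ds,
\end{equation}
with $C$ independent of $m$. Let $\rho$ be a second bounded solution with $\sup_t\|\nabla\rho_t\|_{[1]}<\infty$, and let $w=m-\rho$. Subtracting the two identities \eqref{eq:duh} gives
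\begin{equation}\label{eq:diff}
\|w_t*\psi_\ell\|_{[1]}\leq C\|w_0\|_{[1]}+C\int_0^t\Big(r_s^{-\gamma}\|w_s\|_{[1]}+\|\nabla\rho_s\|_{[1]}\|K^{r_s}*w_s\|_{L^\infty}\Big)ds,
\end{equation}
where $C$ depends on the solutions only through their $L^\infty$ bounds. If $w_0=0$, we use \eqref{eq:Kf}, let $\ell\to0$, and get $w=0$ from Gronwall's lemma. This proves uniqueness.

Next take $m=\rho(\cdot+h)$. Then $\|w_s\|_{[1]}\leq|h|\|\nabla\rho_s\|_{[1]}$, and $\|K^{r}*w_s\|_{L^\infty}\leq|h|\|\nabla K^r*\rho_s\|_{L^\infty}\leq C|h|r^{-\gamma}$. Divide \eqref{eq:diff} by $|h|$, then let $\ell\to0$ and $h\to0$. Gronwall's lemma gives
\begin{equation}\label{eq:lip}
\sup_{t\leq T}\|\nabla\rho_t\|_{[1]}\leq C\Big(T,\sup_{t\leq T}\|\rho_t\|_{L^\infty}\Big)\,\|\nabla\rho_0\|_{[1]}.
\end{equation}

$\diamond$ \emph{Step 2: existence.} The kernels $K^\e*\psi_{\e/2}$ are smooth with bounded derivatives. They satisfy \eqref{eq:H} uniformly in $\e$, and converge to $K$ uniformly away from the origin. For each of them the McKean--Vlasov equation is solved by the usual fixed point argument \cite{Szn}. Since the noise is additive, its stochastic flow and the inverse flow have deterministically bounded derivatives on bounded time intervals. The time marginals $\rho^\e$ are therefore bounded solutions with $\sup_{t\leq T}\|\nabla\rho^\e_t\|_{[1]}<\infty$ for all $T$.

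By \eqref{eq:apriori}, $\rho^\e\leq\|\rho_0\|_{L^\infty}+1$ on an interval $[0,T_0]$ that depends on $\rho_0$ only through $\|\rho_0\|_{L^\infty}$, and not on $\e$. On this interval \eqref{eq:lip} holds uniformly in $\e$. Formula \eqref{eq:weak} gives weak equicontinuity in time, and it gives tightness when applied to $\zeta(\cdot/R)$ with $R$ large. We extract a weak limit. It solves \eqref{eq:weak}, because the contribution of $|y-z|\leq r$ to $\BB$ is $O(r^{2-\gamma})$ uniformly in $\e$. It is Lipschitz and of bounded variation, uniformly in time, hence bounded in $W^{1,1}\cap W^{1,\infty}$.

Iterating gives a maximal solution. If $T^*<\infty$ and $\|\rho_t\|_{L^\infty}$ stayed bounded along a sequence $t\to T^*$, we could restart from these times and pass $T^*$.
\end{proof}

\section{Convergence of the empirical measure}\label{sec:conv}

We prove Theorem \ref{thm:main}$(i)$. We may assume that $N$ is large. Let
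\[
\ell=N^{-(1-\eta)/d},\qquad m_t=\mu_t*\psi_\ell,\qquad w_t=m_t-\rho_t,\qquad M=2+\sup_{t\leq T}\|\rho_t\|_{L^\infty}.
\]
The set $\KK=\{x:\|\mu_x*\psi_\ell\|_{L^\infty}\leq M\}$ is closed. For $x\in\KK$ we have $\mu_x(B(y,\ell))\leq C_0\ell^d$ for all $y$. Hence $\KK\subset\OO_{n-1}$ with $n=\lceil C_0N^\eta\rceil+1$. We set
\[
k_0=\frac{12}{2-a}>6,\qquad\delta=\ell\,n^{-k_0},\qquad\kappa=(\ell/\delta)^{d+1}.
\]
Then \eqref{eq:scales} holds and $n^5\delta\leq\ell$. We take $\eta\in(0,1/2)$ so small that
\begin{equation}\label{eq:eta}
\kappa\,\ell^{(a-\gamma)/2}\leq1/n\qquad\text{for large }N.
\end{equation}

Let $\Omega_0=\{\|w_0\|_{L^\infty}\leq n^{-1/4}\}$. Define
\[
\tau=T\wedge\inf\{t:\|m_t\|_{L^\infty}>M-1\}\ \text{ on }\Omega_0,\qquad\tau=0\ \text{ otherwise}.
\]
Particles jump one at a time, and a jump changes $m_t$ by at most $C/n$. On $\Omega_0$ we therefore have $X_t\in\KK$ for all $t\leq\tau$, including $t=\tau$.

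\subsection{Consistency}
The empirical measure satisfies \eqref{eq:duh} up to small errors.

\begin{proposition}\label{prop:cons}
Fix $\bar t\in(0,T]$, and define the frame \eqref{eq:frame} up to time $\bar t\wedge\tau$ from $m_s=\mu_s*\psi_\ell$. On $\Omega_0$, for $t\leq\bar t\wedge\tau$,
\begin{equation}\label{eq:cons}
(G_{\bar t-t}*\mu_t)(\xi_t(y))=(G_{\bar t}*\mu_0)(y)+\int_0^tQ_s[m_s](\xi_s(y))\,ds+\EE_t(y)+\MM_t(y),
\end{equation}
where $\|\EE_t\|_{[1]}\leq C/n$ and, for every $q\geq2$,
\begin{equation}\label{eq:mart}
\E\int_{\R^d}\sup_{t\leq\bar t\wedge\tau}|\MM_t(y)|^q\,dy\leq C_q\,n^{-q/2}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $y$. The process $\xi_s(y)$ is adapted, because it solves a forward equation. We apply Lemma \ref{lem:ito} to
\[
\lal\mu^\flat_x,\varphi_s\ral=\lal\mu_x,\varphi_s\ral+\tfrac1NR_{\varphi_s}(x),\qquad\varphi_s=G_{\bar t-s}(\cdot-\xi_s(y)),
\]
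and call $\MM_t(y)$ the martingale part. Fix $s<\bar t\wedge\tau$, drop the index $s$, and write $x=X_s$ and $\xi=\xi_s(y)$. By \eqref{eq:back} and \eqref{eq:transl}, the drift equals
\[
\frac1N\sum_i\big((K^\delta*\mu)(x_i)-b(\xi)\big)\cdot\big(\nabla\varphi(x_i)+\nabla_iR_\varphi\big)+\frac1N\Big(\sum_iL_iR_\varphi-R_{L\varphi}\Big).
\]
This is $Q[m](\xi)+\II_1+\dots+\II_5$, where
\begin{align*}
\II_1&=\BB_{K^\delta-K^\ell}(\mu,\mu;\varphi)-\BB_{K-K^\ell}(m,m;\varphi),\\
\II_2&=\BB_{K^\ell-K^r}(\mu,\mu;\varphi)-\BB_{K^\ell-K^r}(m,m;\varphi),\\
\II_3&=\big\lal\mu,(K^r*\mu-b)\cdot\nabla\varphi\big\ral+\big\lal\mu-m,(b-b(\xi))\cdot\nabla\varphi\big\ral,\\
\II_4&=\frac1N\sum_i\big((K^\delta*\mu)(x_i)-b(\xi)\big)\cdot\nabla_iR_\varphi,\\
\II_5&=\frac1N\Big(\sum_iL_iR_\varphi-R_{L\varphi}\Big).
\end{align*}
Let $h=\Gamma_r(\cdot-\xi)$ and $\bar h=\lal m,h\ral=(\Gamma_r*m)(\xi)$. Since $\ell\leq r$, we have $\lal\mu,h\ral\leq C\bar h$. As a function of $y$, $\bar h$ is bounded in $L^1\cap L^\infty$, uniformly in $s$. We use Lemma \ref{lem:use}$(ii)$ throughout.

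$\diamond$ \emph{Estimate of $\II_1$.} The kernel $K^\delta-K^\ell$ is supported in $\delta\leq|z|\leq2\ell$. Hence
\begin{equation}\label{eq:near}
|K^\delta-K^\ell|*\mu\leq C\ell^d\delta^{1-d-\gamma}\leq C\kappa\,\ell^{1-\gamma}.
\end{equation}
For $|z-z'|\leq2\ell$ we have $|\nabla\varphi(z)-\nabla\varphi(z')|\leq C|z-z'|r^{-2}h(z)$. Since $m\leq M$ and $\gamma<2$, we get
\[
|\II_1|\leq C\kappa\,\ell^{2-\gamma}r^{-2}\,\bar h.
\]

$\diamond$ \emph{Estimate of $\II_2$.} Let $\Phi(z,z')=(\nabla\varphi(z)-\nabla\varphi(z'))\cdot(K^\ell-K^r)(z-z')$. This $C^1$ function is supported in $\ell\leq|z-z'|\leq2r$, and $|\nabla\Phi|\leq Cr^{-2}h(z)|z-z'|^{1-d-\gamma}$. Replacing $\mu$ by $m$ moves each argument of $\Phi$ by at most $\ell$. This changes $\Phi$ by at most
\[
C\ell\,r^{-2}h(z)(\ell+|z-z'|)^{1-d-\gamma}\mb_{|z-z'|\leq4r}.
\]
By \eqref{eq:Kmu}, $|\II_2|\leq C(\ell^{2-\gamma}r^{-2}+\ell\,r^{-1-\gamma})\bar h$.

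$\diamond$ \emph{Estimate of $\II_3$.} We have $b=(K^r*\mu)*\psi_\ell$, so \eqref{eq:Kmu} gives $|K^r*\mu-b|\leq C\ell r^{-\gamma}$ and $|\nabla b|\leq Cr^{-\gamma}$. The gradient of $(b-b(\xi))\cdot\nabla\varphi$ is then at most $Cr^{-1-\gamma}h$. Hence $|\II_3|\leq C\ell\,r^{-1-\gamma}\bar h$.

$\diamond$ \emph{Estimate of $\II_4$.} By \eqref{eq:near}, \eqref{eq:Kmu} and the previous step,
\[
|(K^\delta*\mu)(x_i)-b(\xi)|\leq C\kappa\,\ell^{1-\gamma}+Cr^{-\gamma}(r+|x_i-\xi|).
\]
By \eqref{eq:R1} and $n^5\delta\leq\ell$, we have $|\nabla_iR_\varphi|\leq C\ell\,(r+|x_i-\xi|)^{-2}h(x_i)$. Hence
\[
|\II_4|\leq C(\kappa\,\ell^{2-\gamma}r^{-2}+\ell\,r^{-1-\gamma})\bar h.
\]

$\diamond$ \emph{Estimate of $\II_5$.} By \eqref{eq:R3} and Lemma \ref{lem:use}$(i)$, $|L_iR_\varphi|\leq Cn^5\delta^{2-a}r^{-2}h(x_i)$. By \eqref{eq:R0}, $N^{-1}|R_{L\varphi}|\leq C\lambda^2r^{-2-a}\bar h$. Hence $|\II_5|\leq Cn^5\delta^{2-a}r^{-2}\bar h$.

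$\diamond$ \emph{The term $\EE$.} It consists of $\int_0^t(\II_1+\dots+\II_5)ds$ and of the values of $\pm N^{-1}R_\varphi$ at times $0$ and $t$. By \eqref{eq:R0}, these values are at most $C(\lambda/\ell)^2\bar h$. Lemma \ref{lem:use}$(iii)$, \eqref{eq:eta} and the choice of $k_0$ give
\[
\|\EE_t\|_{[1]}\leq C\Big(\kappa\,\ell^{a-\gamma}+\ell^{(a-\gamma)/2}+n^5(\delta/\ell)^{2-a}+(\lambda/\ell)^2\Big)\leq\frac Cn.
\]

$\diamond$ \emph{The martingale.} All the other terms of \eqref{eq:cons} are jointly measurable and defined for all $y$ at once. We use the version of $\MM$ that they determine. By \eqref{eq:R2} and $n^5\delta\leq r$, a jump $z$ of particle $i$ changes $\MM(y)$ by at most
\[
\frac CN\Big(1\wedge\frac{|z|}r\Big)\big(h(x_i)+h(x_i+z)\big)\leq\frac C{Nr^d}\leq\frac Cn.
\]
By Lemma \ref{lem:use}$(i)$, the predictable bracket has density at most $CN^{-1}r^{-d-a}\bar h$. By Lemma \ref{lem:use}$(iii)$, its value $V(y)$ at time $\bar t\wedge\tau$ satisfies $\|V\|_{[1]}\leq C/(N\ell^d)\leq C/n$. Kunita's inequality \cite[Theorem 4.4.23]{App} bounds the $q$-th moment of the supremum by that of $V^{1/2}$ plus the expected sum of the $q$-th powers of the jumps. Thus
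\[
\E\sup_t|\MM_t(y)|^q\leq C_q\,\E\big[V(y)^{q/2}+n^{2-q}V(y)\big]\leq C_q\,n^{1-q/2}\,\E V(y).
\]
Integrating in $y$ proves \eqref{eq:mart}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}$(i)$}
Suppose that $u$ is $CN^2$-Lipschitz and that $|u|\leq A+|g|$ for a constant $A$. Averaging over balls of radius $N^{-3}$ gives
\begin{equation}\label{eq:sup}
\|u\|_{L^\infty}\leq A+CN^{-1}+CN^{3d/q}\|g\|_{L^q}.
\end{equation}
This applies to $w_t$ and to $w_t\circ\xi_t$, since $|\nabla m_t|\leq C\ell^{-d-1}\leq CN^2$. We take $q>p$ so large that $N^{3d/q}n^{-1/3}=o(n^{-1/4})$. We also note that $\|\rho_t*\psi_\ell-\rho_t\|_{[1]}\leq C\ell\leq C/n$.

$\diamond$ \emph{Step 1: the good event.} At each point $y$, the function $g=m_0-\rho_0*\psi_\ell$ is a sum of independent centred variables bounded by $C/n$, with total variance at most $Cn^{-1}(\rho_0*\psi_\ell)(y)$. Rosenthal's inequality gives $\E\|g\|_{L^q}^q\leq C_qn^{-q/2}$. So $\|g\|_{L^q}\leq n^{-1/3}$ outside an event of probability $C_qn^{-q/6}$, and \eqref{eq:sup} shows that $\Pb(\Omega_0^c)\leq C_qn^{-q/6}$.

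Let $\Omega_1\subset\Omega_0$ be the event on which $\|\sup_t|\MM_t|\|_{L^q}\leq n^{-1/3}$ for each of the times $\bar t=jTN^{-4}$, $1\leq j\leq N^4$. By \eqref{eq:mart},
\begin{equation}\label{eq:good}
\Pb(\Omega_1^c)\leq C_qN^4n^{-q/6}.
\end{equation}

$\diamond$ \emph{Step 2: Gronwall's lemma.} We work on $\Omega_1$. Let $t\leq\tau$, and choose $\bar t$ in the grid with $0\leq\bar t-t\leq TN^{-4}$. Then
\[
\|G_{\bar t-t}-\psi_\ell\|_{[1]}\leq(\bar t-t)\|L\psi_\ell\|_{[1]}\leq C/N,
\]
so $G_{\bar t-t}*(\mu_t-\rho_t)$ differs from $w_t$ by at most $C/n$ in the norm $\|\cdot\|_{[1]}$. Since $\|w_0\|_{L^1}\leq2$, interpolation gives $\|G_{\bar t}*(\mu_0-\rho_0)\|_{[p]}\leq Cn^{-1/(4p')}$. We subtract \eqref{eq:duh}, written in the same frame, from \eqref{eq:cons}. By Lemma \ref{lem:stab} and \eqref{eq:Kf},
\[
|w_t\circ\xi_t|\leq u_t+|\MM_t|,\qquad\text{where}\quad\|u_t\|_{[p]}\leq Cn^{-1/(4p')}+C\int_0^t(t-s)^{-\gamma/a}\|w_s\|_{[p]}\,ds
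\]
and $u_t\geq0$. By \eqref{eq:sup}, $\|w_t\|_{L^\infty}\leq\|u_t\|_{L^\infty}+Cn^{-1/4}$. The function $(|w_t\circ\xi_t|-u_t)_+$ has $L^1$ norm at most $C$ and $L^q$ norm at most $n^{-1/3}$. Its $L^p$ norm is therefore at most $Cn^{-1/(3p')}$. Altogether,
\[
\|w_t\|_{[p]}\leq Cn^{-1/(4p')}+C\int_0^t(t-s)^{-\gamma/a}\|w_s\|_{[p]}\,ds\qquad\text{for all }t\leq\tau.
\]
Hence $\sup_{t\leq\tau}\|w_t\|_{[p]}\leq Cn^{-1/(4p')}$. If $\tau<T$, right continuity would give $\|w_\tau\|_{L^\infty}\geq1$, which is impossible for large $N$. We have shown that
\begin{equation}\label{eq:concl}
\tau=T\quad\text{and}\quad\sup_{t\leq T}\|w_t\|_{[p]}\leq CN^{-\eta/(4p')}\qquad\text{on }\Omega_1.
\end{equation}
Since $q$ can be arbitrarily large in \eqref{eq:good}, this proves \eqref{eq:main} with $\theta=\eta/(5p')$. Finally, on $\Omega_1$,
\[
d_{BL}(\mu_t,\rho_t)\leq\ell+\|w_t\|_{L^1}=\ell+2\int(\rho_t-m_t)_+\leq\ell+2\int\rho_t\wedge N^{-\theta}.
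\]
The right-hand side tends to $0$ uniformly in $t$, because $(\rho_t)_{t\leq T}$ is tight. \qed

\section{Convergence of the trajectories}\label{sec:traj}

We now assume $\alpha<d+1$, so that $\gamma<1$. We keep $\ell,n,k_0,\KK,\tau,\Omega_0,\Omega_1$ from Section \ref{sec:conv}, but we use the construction of Section \ref{sec:cluster} with a new value of $\delta$. Let
\[
\beta=d+\gamma-1\in(1,d),\qquad\delta=N^{-1/(d+\gamma-a)},\qquad\e=n^{k_0}\delta.
\]
Then $|K(y)|\leq C|y|^{-\beta}$ near the origin, and $\delta$ is the distance at which this bound on the pair force balances the noise:
\begin{equation}\label{eq:balance}
N^{-1}\delta^{-\beta}=\delta^{1-a}.
\end{equation}
Since $d+\gamma-a<d$, we have $4n\lambda\leq\e\leq\ell$ for $\eta$ small and $N$ large. We fix $\sigma$ with $\max(\beta,d+a-2)<\sigma<d$.

For $x\in\KK$, write $\mu=\mu_x$ and $v=K^\ell*\mu$. By \eqref{eq:Kmu}, applied with $r=1$ and with $r=\max(\ell,|y-y'|)$ when $|y-y'|\leq1$,
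\begin{equation}\label{eq:holder}
\|v\|_{L^\infty}\leq C,\qquad|v(y)-v(y')|\leq C|y-y'|^{1-\gamma}.
\end{equation}
Define
\[
D_i=\frac1N\sum_{j\neq i}(\e+|x_i-x_j|)^{-\sigma},\qquad\omega_i=\sum_{j\neq i}\Big(1+\frac{|x_i-x_j|}\lambda\Big)^{-d-a},
\]
and let $D$ and $\omega$ be their averages over $i$. With the notation of Lemma \ref{lem:R},
\begin{equation}\label{eq:omega}
\mb_i(x_i)+\delta^{a-2}\int(|z|\wedge\delta)^2\,\mb_i(x_i+z)\,\nu(dz)\leq C\omega_i,\qquad\omega_i\leq\min\big(Cn,\,N\e^\sigma D_i\big).
\end{equation}
Indeed, the first left-hand side is always bounded, and $\omega_i\geq c$ if some $x_j$ with $j\neq i$ is within $8\lambda$ of $x_i$. Otherwise each $j$ contributes at most $C\delta^a\lambda^d|x_i-x_j|^{-d-a}$. The bounds on $\omega_i$ follow from $x\in\OO_n$ and $\lambda\leq\e\leq\ell$.

\subsection{Clusters are rare}
The correction $S_k$ in \eqref{eq:tagged} has a drift of order $\delta^{1-a}$ while particle $k$ is in a cluster. For $a\geq1$ we must show that this seldom happens.

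\begin{lemma}\label{lem:rare}
If $a\geq1$, then $\E\int_0^\tau D(X_t)\,dt\leq C$ for large $N$.
\end{lemma}

\begin{proof}
Since $a<\sigma<d$, we can define the even positive function $f=\int_0^\infty t^{(d-\sigma)/a}\,\hk_{t+\e^a}\,dt$. An integration by parts gives
\[
Lf=-\frac{d-\sigma}a\int_0^\infty t^{(d-\sigma)/a-1}\,\hk_{t+\e^a}\,dt.
\]
By \eqref{eq:heat}, $|\nabla^k\hk_{t+\e^a}(z)|\leq C(t^{1/a}+\e+|z|)^{-d-k}$. For $k=0$ the reverse inequality holds when $t\geq(\e+|z|)^a$. Hence
\begin{equation}\label{eq:f}
|\nabla^kf(z)|\leq C_k(\e+|z|)^{a-\sigma-k},\quad Lf(z)\leq-c(\e+|z|)^{-\sigma},\quad|\nabla Lf(z)|\leq C(\e+|z|)^{-\sigma-1}.
\end{equation}
The function $H(x)=\lal\mu^\flat_x,f*\mu_x^\flat\ral$ is nonnegative, flat and in $C^2_b$. We claim that
\begin{equation}\label{eq:lyap}
\GG H\leq C-c'D\qquad\text{on }\KK
\end{equation}
for some $c'>0$. Let us first see why this suffices. Passing from $\mu_x$ to $\mu_x^\flat$ moves points by at most $3\lambda\leq\e/2$. Since $\rho_0$ is bounded and $\sigma-a<d$, we get $\E H(X_0)\leq C(1+N^{-1}\e^{a-\sigma})\leq C(1+\delta^{d+\gamma-\sigma})\leq C$. The lemma then follows from \eqref{eq:lyap} and Lemma \ref{lem:ito}.

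To prove \eqref{eq:lyap}, fix $x\in\KK$ and freeze the function $\varphi=f*\mu^\flat_x$. With $\Delta_{i,z}=\mu^\flat_{x^{i,z}}-\mu^\flat_x$, we have $\GG H=2(\II_1+\II_2+\II_3)+\II_4$, where
\begin{align*}
\II_1&=\lal\mu,L\varphi+v\cdot\nabla\varphi\ral,&\II_2&=\BB_{K^\delta-K^\ell}(\mu,\mu;\varphi),\\
\II_3&=\frac1N\GG R_\varphi,&\II_4&=\sum_i\int\lal\Delta_{i,z},f*\Delta_{i,z}\ral\,\nu(dz).
\end{align*}
Both $\mu$ and $\mu_x^\flat$ give mass at most $Cn/N$ to cubes of side $\ell$. So, for any $e>d$,
\begin{equation}\label{eq:sum}
\big\|(\e+|\cdot|)^{-e}*(\mu+\mu_x^\flat)\big\|_{L^\infty}\leq C\frac nN\e^{-e}.
\end{equation}
This applies to $e=\sigma+2-a$ and to $e=\sigma+1$. We call a term \emph{negligible} if it is bounded by $Cn^7(\delta/\e)^{2-a}D=Cn^{-5}D$.

$\diamond$ \emph{Estimate of $\II_1$.} Replacing $\varphi$ by $f*\mu$ produces the error $\lal\mu^\flat_x-\mu,g\ral$, where
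\[
g(z)=\int\big(Lf(y-z)+v(y)\cdot\nabla f(y-z)\big)\mu(dy).
\]
By \eqref{eq:f}, \eqref{eq:sum} and $a\geq1$, we have $|\nabla g|\leq C\frac nN\e^{-\sigma-1}$. Only the points with $\mb_i(x_i)=1$ are moved in $\mu_x^\flat$. By \eqref{eq:omega}, the error is at most $C\lambda\,\omega\frac nN\e^{-\sigma-1}\leq Cn^3(\delta/\e)D$, which is negligible. Next, $\lal\mu,Lf*\mu\ral\leq Lf(0)/N-cD$. By symmetrization and \eqref{eq:holder},
\[
\lal\mu,v\cdot\nabla f*\mu\ral\leq\frac C{N^2}\sum_{i\neq j}(\e+|x_i-x_j|)^{a-\gamma-\sigma}\leq\frac c2D+C,
\]
because $-\sigma<a-\gamma-\sigma<0$. Thus $\II_1\leq Lf(0)/N-\frac c2D+C$, up to a negligible term.

$\diamond$ \emph{Estimate of $\II_2$.} For all $z,z'$,
\[
|\nabla f(z)-\nabla f(z')|\leq C\e^{a-2}|z-z'|\big((\e+|z|)^{-\sigma}+(\e+|z'|)^{-\sigma}\big).
\]
To see this, assume $|z|\leq|z'|$. Use the bound on $\nabla^2f$ if $|z-z'|\leq(\e+|z|)/2$, and the bound on $\nabla f$ otherwise. When $z=0$ the first term in the bracket can be omitted, since $\nabla f(0)=0$.

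Let $y=P_\pi x$ with $\vartheta_\pi(x)\neq0$, and let $i\neq j$. We apply this inequality to $z=x_i-y_l$ and $z'=x_j-y_l$, and sum over $l$. As $|y_l-x_l|\leq\e/2$, all terms are controlled by $N(D_i+D_j)$, except possibly $(\e+|x_i-y_i|)^{-\sigma}$ and its analogue for $j$. If $y_i=x_i$, this term can be omitted. Otherwise $x_i$ has a neighbour within $3\lambda$, and $\e^{-\sigma}\leq CND_i$. Averaging over $\pi$ gives
\[
|\nabla\varphi(x_i)-\nabla\varphi(x_j)|\leq C\e^{a-2}|x_i-x_j|(D_i+D_j).
\]
By \eqref{eq:balance}, $|z||(K^\delta-K^\ell)(z)|\leq C\delta^{1-\beta}=CN\delta^{2-a}$. Each point has at most $Cn$ neighbours within $2\ell$. Hence $|\II_2|\leq Cn(\delta/\e)^{2-a}D$ is negligible.

$\diamond$ \emph{Estimate of $\II_3$.} Since $a\geq1$, we have $|K^\delta*\mu|\leq C+C\frac nN\delta^{-\beta}\leq Cn\delta^{1-a}$. By \eqref{eq:sum}, $|\nabla^2\varphi|\leq C\frac nN\e^{a-\sigma-2}$. Then \eqref{eq:R1}, \eqref{eq:R3} and \eqref{eq:omega} give
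\[
|\II_3|\leq Cn^6\delta^{2-a}\,\frac nN\e^{a-\sigma-2}\,\omega\leq Cn^7(\delta/\e)^{2-a}D,
\]
which is negligible.

$\diamond$ \emph{Estimate of $\II_4$.} Write $\Delta_{i,z}=\Delta^0+\Delta^1$, where $\Delta^0=\frac1N(\delta_{x_i+z}-\delta_{x_i})$. Then $\lal\Delta^1,g\ral=\frac1N(R_g(x^{i,z})-R_g(x))$ for every $g$. The main part is
\[
\sum_i\int\lal\Delta^0,f*\Delta^0\ral\,\nu(dz)=\frac2N\int\big(f(0)-f(z)\big)\nu(dz)=-\frac2NLf(0).
\]
It cancels the diagonal term in $2\II_1$. The remaining integrand is $\lal\Delta^1,g\ral$ with $g=f*(2\Delta^0+\Delta^1)$. By \eqref{eq:f}, \eqref{eq:R2} and $n^5\delta\leq\e$,
\[
\|\nabla^2g\|_{L^\infty}\leq\frac CN\e^{a-\sigma-2}\Big(1\wedge\frac{|z|}\e\Big)+\frac CNn^5\delta(|z|\wedge\delta)\,\e^{a-\sigma-4}\leq\frac CN\e^{a-\sigma-2}\,\frac{|z|\wedge\delta}\delta.
\]
We apply \eqref{eq:R2} once more, integrate using \eqref{eq:omega}, and sum over $i$. The result is at most $CN^{-1}n^5\e^{a-\sigma-2}\delta^{2-a}\omega$, which is negligible.

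Adding the four estimates gives $\GG H\leq C-(c-Cn^{-5})D$. This proves \eqref{eq:lyap} for large $N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}$(ii)$}
For $x\in\KK$ let $W=\frac1N\sum_i|((K^\delta-K^\ell)*\mu)(x_i)|$. By \eqref{eq:transl},
\[
\GG S_k=\sum_i\big((K^\delta*\mu)(x_i)-v(x_k)\big)\cdot\nabla_iS_k+\sum_iL_iS_k.
\]
Only indices with $|x_i-x_k|\leq\ell$ contribute to the first sum. Lemma \ref{lem:R}, \eqref{eq:holder} and \eqref{eq:omega} therefore give
\[
\frac1N\sum_k|\GG S_k|\leq Cn^5\big(\ell^{1-\gamma}+W+\delta^{1-a}\omega\big).
\]
By \eqref{eq:R2} for $S$ and Doob's inequality,
\[
\frac1N\sum_k\E\sup_{t\leq\tau}|\MM^{S_k}_t|^2\leq Cn^{10}\delta^{2-a}.
\]

If $a<1$, then \eqref{eq:balance} and \eqref{eq:omega} give $W+\delta^{1-a}\omega\leq Cn\delta^{1-a}$. If $a\geq1$, we use
\[
|z|^{-\beta}\leq C\ell^{\sigma-\beta}(\e/\delta)^\sigma(\e+|z|)^{-\sigma}\quad\text{for }\delta\leq|z|\leq2\ell,\qquad\delta^{1-a}\omega\leq\delta^{-\beta}\e^\sigma D.
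\]
These give $W+\delta^{1-a}\omega\leq Cn^{k_0\sigma}\ell^{\sigma-\beta}D$, and Lemma \ref{lem:rare} applies.

In both cases, each error is bounded by a fixed power of $n$ times a fixed positive power of $\ell$ or $\delta$. The same is true of $|S_k|\leq3\lambda$. These exponents do not depend on $\eta$, while $n\leq CN^\eta$ and $\delta\leq\ell\leq N^{-1/(2d)}$. So, for $\eta$ small enough, there is $\theta_1>0$ such that \eqref{eq:tagged} becomes
\[
X^k_t=X^k_0+\int_0^t(K^\ell*\mu_s)(X^k_s)\,ds+Z^k_t+e^k_t\quad(t\leq\tau),\qquad\frac1N\sum_k\E\sup_{t\leq\tau}|e^k_t|\leq CN^{-\theta_1}.
\]
On $\Omega_1$ we have $\tau=T$. Writing
\[
K^\ell*\mu_s-K*\rho_s=K^\ell*(\mu_s-m_s)+(K^\ell-K)*m_s+K*w_s,
\]
we see from \eqref{eq:Kmu} and \eqref{eq:concl} that this difference is uniformly bounded by $C(\ell^{1-\gamma}+N^{-\theta})$. Since $K*\rho_s$ is Lipschitz, Gronwall's lemma gives, on $\Omega_1$,
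\[
\sup_{t\leq T}|X^k_t-\bar X^k_t|\leq C\Big(\ell^{1-\gamma}+N^{-\theta}+\sup_{t\leq\tau}|e^k_t|\Big).
\]
We average over $k$, take expectations, and use \eqref{eq:good} on the complement of $\Omega_1$. \qed

\appendix
\section{Remarks on the range of exponents}\label{app}

These remarks explain the hypotheses and are not used in the proofs.

\emph{The threshold $\alpha=d+a$.} Take $K(y)=-\chi y/|y|^\alpha$ with $d<\alpha<d+2$. Then $-\nabla\cdot(K*u)=c\chi(-\Delta)^{(\alpha-d)/2}u$ with $c>0$. After linearizing \eqref{eq:PDE} around a constant density $\bar\rho>0$, the Fourier mode $k$ grows at the rate $c\chi\bar\rho|k|^{\alpha-d}-|k|^a$. This rate is unbounded above if $\alpha>d+a$, and also if $\alpha=d+a$ and $\chi\bar\rho$ is large. The same threshold appears for the particles. Attraction beats the noise for a pair below the distance $N^{-1/(\alpha-a)}$, which is much smaller than the interparticle distance $N^{-1/d}$ exactly when $\alpha<d+a$.

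\emph{The role of jumps.} The proof does not extend to $a=2$, because the factor $(\delta/\ell)^{2-a}$ is then no longer small. That factor measures the part of the noise carried by jumps too short to take a particle out of its cluster. For $a<2$ this part is negligible, and longer jumps break clusters up however strong the force inside them is.

\emph{What is left open.} We have not optimized $\theta$ and $\theta'$. We prove nothing after the time $T^*$ or for the mean field limit when $\alpha\geq d+a$. For $d+1\leq\alpha<d+a$ we obtain the convergence of the empirical measure, but not that of individual trajectories.

\end{document}
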